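\documentclass[10pt]{amsart}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb,enumerate,thm-restate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cL{\mathcal L}

\title{On repeated angles in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pach and Sharir showed in 1992 that a given angle $\alpha\in(0,\pi)$ occurs $O(N^2\log N)$ times among $N$ points in the plane, and left open whether this is sharp for every $\alpha$. We find the order of magnitude of the maximum for all $\alpha$: it is $N^2\log N$ if $\cot\alpha$ is algebraic, and $N^2$ otherwise.

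The upper bound follows from a general statement about configurations that nearly attain the Szemer\'edi--Trotter bound. For a discrete valuation of residue characteristic zero, almost all rich lines through a typical point have slopes of the same valuation.

The proof passes to neighbouring points, in a sense on which the rich lines agree. This turns a sparse incidence problem into a dense one, which we solve by examining the coefficients of the lines one digit at a time.
\end{abstract}

\maketitle

\section{Introduction}

How often can one angle $\alpha\in(0,\pi)$ occur in a set of $N$ points in $\R^2$? Let $f_\alpha(N)$ be the largest possible number of ordered triples $(p,x,q)$ in such a set with $\angle pxq=\alpha$. There are two basic examples. If one splits the points evenly between two rays making the angle $\alpha$, and adds their common endpoint, then the number of triples is of order $N^2$. If $\alpha=\pi/2$, the square grid does better by a factor of $\log N$.

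We write $X=O(Y)$, $X\ll Y$, $Y\gg X$ or $Y=\Omega(X)$ if $X\le CY$ for an absolute constant $C$, and $X=\Theta(Y)$ if $X\ll Y\ll X$. A subscript indicates a parameter on which the constant may depend. Logarithms are natural.

The question goes back to Conway, Croft, Erd\H{o}s and Guy \cite{CCEG}. Pach and Sharir \cite{PS} proved that
\begin{equation}\label{e:PS}
f_\alpha(N)\ll N^2\log N
\end{equation}
for every $\alpha$, and used planar lattices to show that this is sharp when $\cot^2\alpha$ is rational. Whether \eqref{e:PS} is sharp for all angles has remained open; see \cite[Section 6.2]{BMP}. To our knowledge, the bound $f_\alpha(N)=o(N^2\log N)$ has not been established for any $\alpha$.

The difficulty is as follows. For each dyadic $r\le\sqrt N$, the lines with about $r$ points contribute $O(N^2)$ triples, by the Szemer\'edi--Trotter theorem. That theorem is sharp for every $r$, so removing the logarithm requires information about its near-extremal configurations. No classification of these is available. Solymosi \cite{Sol} found small dense subconfigurations in them, and Currier, Solymosi and Yu \cite{CSY} proved a rigidity property. Guth and Silier \cite{GS} built examples over quadratic fields, and Currier \cite{Cur} over arbitrary number fields.

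We prove an arithmetic property of such configurations. Give a point $p=(p_1,p_2)$ the coordinates
\[ z_p=p_1+ip_2,\qquad w_p=p_1-ip_2 .\]
Either coordinate determines $p$. A real line $\ell$ making the angle $\theta$ with the horizontal axis has an equation $w=\beta+\sigma z$ with $\sigma=e^{-2i\theta}$. We call $\sigma=\sigma_\ell$ its \emph{slope}.

\begin{definition}[Admissible valuation]\label{d:val}
An \emph{admissible valuation} on a field $F$ of characteristic zero is a surjective valuation $v:F^*\to\Z$ that vanishes on $\Q^*$. The last condition says that the residue field has characteristic zero. We put $v(0)=\infty$ and $\|a\|=e^{-v(a)}$.
\end{definition}

The model case is the order of vanishing at $\lambda=0$ on $\Q(\lambda)$, with $\lambda$ transcendental. Our general result is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ with the following property. Let $P\subset\R^2$ have $N$ points, and let $v$ be an admissible valuation on a subfield of $\C$ containing $z_p,w_p$ for all $p\in P$. For $2\le r\le\sqrt N$ put
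\begin{equation}\label{e:K}
K=K(N,r)=\min\left\{r^c,\ \exp\Big(c\sqrt{\log(N/r^2)}\Big)\right\}.
\end{equation}
Let $\cL$ be the set of lines containing at least $\max\{2,r/K\}$ and fewer than $2r$ points of $P$. Then one can delete $O(K^{-2}N^2/r^2)$ incidences between $P$ and $\cL$ so that
\[ v(\sigma_\ell)=v(\sigma_{\ell'})\]
for any two remaining incidences $(x,\ell)$, $(x,\ell')$ at the same point.
\end{theorem}

For comparison, the lines with about $r$ points can have $\Omega(N^2/r^2)$ incidences. Theorem \ref{t:main}, together with a construction, settles the problem of repeated angles.

\begin{theorem}\label{t:angles}
Let $\alpha\in(0,\pi)$ and $N\ge3$.
\begin{enumerate}
\item If $\cot\alpha$ is transcendental, then $f_\alpha(N)=\Theta(N^2)$.
\item If $\cot\alpha$ is algebraic, then $f_\alpha(N)=\Theta_\alpha(N^2\log N)$.
\end{enumerate}
\end{theorem}

By Lindemann's theorem, the cotangent of a non-zero algebraic number is transcendental. This gives explicit examples.

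\begin{corollary}
The bound \eqref{e:PS} is sharp for only countably many angles. For instance, the angle of one degree can occur $\Omega(N^2\log N)$ times among $N$ points, whereas the angle of one radian occurs $O(N^2)$ times.
\end{corollary}

\subsection{Discussion}
Our starting point is the idea behind the work of Konyagin, Passant and Rudnev \cite{KPR} on \emph{distinct} angles; see also Solymosi and Zahl \cite{SZ}. They keep only angles whose base points are near-neighbours. Under their order assumption, all vertices agree on which points are neighbours. The objects being counted therefore concentrate on a small set of pairs, and an incidence bound that was too weak becomes effective.

We use the same principle, with rich lines in the role of the vertices. The lines with about $r$ points cover only an $O(1/r)$ proportion of all pairs. However, if they are within a factor $K$ of extremality, they cover a $K^{-O(1)}$ proportion of the neighbouring pairs, however large $r$ may be. A general set satisfies no order assumption, so we take the common notion of neighbours from Matou\v{s}ek's partition theorem \cite[Theorem 3.1]{Mat}. A partition serves a similar purpose in \cite{Sol}. We need the following planar form.

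\begin{theorem}[Matou\v{s}ek]\label{t:part}
Let $P\subset\R^2$ have $N$ points and let $2\le m<N$ be an integer. Then $P$ can be partitioned into classes $Q$, with $m\le|Q|<2m$, so that every line meets $O(\sqrt{N/m})$ classes that it does not contain.
\end{theorem}

The only other quoted result in the proof of Theorem \ref{t:main} is a standard form of the incidence bound of \cite{ST}.

\begin{theorem}[Szemer\'edi--Trotter]\label{t:ST}
For $s\ge2$, a set of $n$ points in $\R^2$ has $O(n^2/s^2+n)$ incidences with the lines that contain at least $s$ of its points.
\end{theorem}

Suppose that two typical rich lines through $x$ have slopes of different valuations. We compare distances along them, alternately in the coordinates $z$ and $w$, and find that the neighbours of $x$ on one of the lines lie at many different $v$-adic distances from $x$. We call such a line \emph{deep}. The main step, Proposition \ref{p:upper}, shows that $m$ points span $O(m^2e^{-c_1\sqrt{\log m}})$ deep lines. Its proof uses \emph{normal} lines, which play the part of the normal intervals of \cite{KPR}.

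Proposition \ref{p:upper} has additive predecessors. Laczkovich and Ruzsa \cite{LR} showed that a pattern with a transcendental cross-ratio has $o(m^2)$ similar copies among $m$ points. For transcendental $\lambda$, Konyagin and {\L}aba \cite{KL} gave a superlinear lower bound for $|A+\lambda A|$, and Conlon and Lim \cite{CL} obtained the sharp form $|A|\exp(\Omega(\sqrt{\log|A|}))$. In our setting the points need not lie on a bounded number of lines, and there is no ambient sumset. Addition appears only in the residue field, separately for each digit. Charging a loss to each digit resembles arguments of P\'alv\"olgyi and Zhelezov \cite{PZ} and of Green, Manners and Tao \cite{GMT}. The loss comes from Lemma \ref{l:young}, a version of the stability of Young's inequality studied by Fournier \cite{Fou} and by Charalambides and Christ \cite{CC}. As we recall, valuations of the coordinates $z,w$ also appear in recent work on pinned distances \cite{OAI}. None of the results in this paragraph is used in our proofs.

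\medskip
\paragraph{\textbf{Generalisations}}
We record the scope and the limits of the argument.

\begin{remark}$\,$
\begin{enumerate}
\item Proposition \ref{p:upper} holds over every field with an admissible valuation. The real numbers enter the proof of Theorem \ref{t:main} through Theorems \ref{t:part} and \ref{t:ST}.
\item Theorem \ref{t:main} fails in positive residue characteristic. Otherwise the $(2+i)$-adic valuation would show that the angle with cotangent $2$ occurs $O(N^2)$ times in the square grid, contrary to Section \ref{s:alg}.
\item The constants in Theorem \ref{t:angles}(1) do not depend on $\alpha$. We do not determine the best ones.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{t:main}}

We first fix the parameters and the notion of neighbours. We then show that, apart from a few exceptions, every violation of the theorem produces a deep line. Finally we bound the number of deep lines. Three lemmata are stated where they are needed and proved in Section \ref{s:lemmata}.

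\subsection{Definitions}~

Let $F$ be a field with an admissible valuation, and let $Q\subset F^2$ be finite, with coordinates $(z,w)$. For $u\in\{z,w\}$, a \emph{$u$-ball} in $Q$ is a set
\[ \{p\in Q:\|u_p-u_x\|\le\rho\},\qquad x\in Q,\quad \rho\ge0.\]
By the ultrametric inequality, two $u$-balls are either nested or disjoint.

\begin{definition}
A line $\ell$ is \emph{deep} in $Q$ if, for some $x\in\ell\cap Q$, the quantity $\|z_p-z_x\|$ takes at least twelve distinct non-zero values as $p$ ranges over $\ell\cap Q$.
\end{definition}

Define integers by $j_0=5$ and $j_{k+1}=4j_k+21$, and let $J=j_{11}$. Let $c_1\in(0,1]$ be the absolute constant in Proposition \ref{p:upper} below, and take $c=c_1/(3J+6)$.

By Theorem \ref{t:ST}, there are $O(K^2N^2/r^2)$ incidences between $P$ and $\cL$. If $K$ is bounded we may delete all of them, so assume that $K$ exceeds a large absolute constant. Put
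\[ t=K^{J+1},\qquad m=\lceil Nt^2/r^2\rceil .\]
Our choice of $c$ gives
\begin{equation}\label{e:par}
K^3t^3\le\min\left\{r,\ \exp\Big(c_1\sqrt{\log(N/r^2)}\Big)\right\}.
\end{equation}
In particular $t^2\le m<N$ and $K^2\le N/r^2$. Call a set of incidences \emph{negligible} if its size is $O(K^{-2}N^2/r^2)$. We will twice use the estimate
\begin{equation}\label{e:negl}
\frac{Nm}{K^2t^2}+N\ll\frac{N^2}{K^2r^2}.
\end{equation}

Apply Theorem \ref{t:part} with this $m$. Write $Q(x)$ for the class of $x$, and call its points the \emph{neighbours} of $x$. A line of $\cL$ contains at most $2r/m\le r/t$ whole classes, so it meets $O(r/t)$ classes in all. Theorem \ref{t:ST} gives $|\cL|\ll K^3N^2/r^3$. Hence
\begin{equation}\label{e:pairs}
|\{(\ell,Q):\ell\in\cL,\ \ell\cap Q\ne\emptyset\}|\ll\frac{K^3N^2}{tr^2}.
\end{equation}

\subsection{Lower bound: Two slopes force a deep line}

\begin{proposition}\label{p:lower}
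After deleting a negligible set of incidences, the following holds. If $(x,\ell)$ and $(x,\ell')$ remain and $\|\sigma_\ell\|<\|\sigma_{\ell'}\|$, then $\ell$ is deep in $Q(x)$.
\end{proposition}

For $u\in\{z,w\}$ and an integer $0\le j\le J$, we define two radii.
\begin{itemize}
\item $R^u_j(x)$ is the least radius for which the $u$-ball about $x$ in $Q(x)$ has at least $mK^{-j}$ points.
\item $\rho^u_j(x,\ell)$ is the least radius for which that ball has at least $tK^{-j}$ points on $\ell$. It is $\infty$ if there is no such radius.
\end{itemize}
The first radius is finite, since $|Q(x)|\ge m$. The second is positive, since $tK^{-j}\ge K\ge2$. Along $\ell$ we have $w_p-w_x=\sigma_\ell(z_p-z_x)$, and therefore
\begin{equation}\label{e:slope}
\rho^w_j(x,\ell)=\|\sigma_\ell\|\,\rho^z_j(x,\ell).
\end{equation}
The next claim says that the lines through a point roughly agree on how far away its neighbours are.

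\begin{claim}\label{c:agree}
All incidences $(x,\ell)$ outside a negligible set satisfy
\begin{equation}\label{e:agree}
\rho^u_{j+5}(x,\ell)\le R^u_j(x)\qquad\text{and}\qquad R^u_{2j+2}(x)\le\rho^u_j(x,\ell)
\end{equation}
for both $u$, each inequality holding whenever its indices lie in $[0,J]$.
\end{claim}

\begin{proof}
Since $J$ is an absolute constant, we may fix $u$ and $j$.

Fix a pair $(\ell,Q)$, and consider the points $x\in\ell\cap Q$ at which the first inequality fails. The ball of radius $R_j^u(x)$ about such a point has at least $mK^{-j}$ points, of which fewer than $tK^{-j-5}$ lie on $\ell$. The maximal ones among these balls are disjoint, so there are at most $2K^j$ of them. They cover all the points under consideration, which therefore number at most $2tK^{-5}$. By \eqref{e:pairs}, the total is negligible.

Suppose that the second inequality fails at $(x,\ell)$. Then the ball of radius $\rho_j^u(x,\ell)$ about $x$ has fewer than $mK^{-2j-2}$ points, of which at least $tK^{-j}$ lie on $\ell$. In every class, take the maximal $u$-balls $U$ with $|U|<mK^{-2j-2}$. These are disjoint. The point $x$ lies in one of them, and for this one $|\ell\cap U|\ge tK^{-j}$. By Theorem \ref{t:ST}, the number of such incidences is
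\[ \ll\sum_U\left(\frac{|U|^2K^{2j}}{t^2}+|U|\right)\le\frac{Nm}{K^2t^2}+N .\]
This is negligible by \eqref{e:negl}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Delete the exceptions to Claim \ref{c:agree}, and omit $x$ from the notation. If $2j+7\le J$, then \eqref{e:agree} gives
\begin{equation}\label{e:compare}
\rho^u_{2j+7}(\ell')\le R^u_{2j+2}\le\rho^u_j(\ell),
\end{equation}
and the same holds with $\ell$ and $\ell'$ exchanged. Let $4j+21\le J$. Using \eqref{e:compare} once for $z$ and once for $w$, together with \eqref{e:slope}, we get
\[
\rho^z_{4j+21}(\ell)\le\rho^z_{2j+7}(\ell')=\frac{\rho^w_{2j+7}(\ell')}{\|\sigma_{\ell'}\|}\le\frac{\rho^w_j(\ell)}{\|\sigma_{\ell'}\|}=\frac{\|\sigma_\ell\|}{\|\sigma_{\ell'}\|}\,\rho^z_j(\ell).
\]
Also $\rho^z_5(\ell)\le R^z_0<\infty$. It follows that
\[ \infty>\rho^z_{j_0}(\ell)>\rho^z_{j_1}(\ell)>\dots>\rho^z_{j_{11}}(\ell)>0 .\]
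Each of these twelve radii equals $\|z_p-z_x\|$ for some $p\in\ell\cap Q(x)$.
\end{proof}

\subsection{Upper bound: Counting deep lines}~

This subsection does not depend on the parameters chosen above.

\begin{proposition}\label{p:upper}
There is an absolute constant $c_1\in(0,1]$ with the following property. Let $F$ be a field with an admissible valuation, and let $Q\subset F^2$ consist of $m\ge2$ points with distinct $z$-coordinates. Then the number of lines that are deep in $Q$ is
\[ O\left(m^2\exp\big(-c_1\sqrt{\log m}\big)\right).\]
\end{proposition}

The first lemma arranges for many deep lines to use the same scales.

\begin{restatable}{lemma}{threeSets}\label{l:sets}
Let $3\le M\le m$, and suppose that at least $m^2/M$ lines are deep in $Q$. Then there are disjoint sets $A,B,C\subset Q$, and a set $L$ of $\Omega(m^2/M^6)$ lines, such that each line of $L$ contains exactly two points of $A$, two of $B$ and one of $C$. Moreover, after a translation of the $z$-coordinate,
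\[ v(z_p)>v(z_s)>v(z_q)\qquad\text{for all } p\in A,\ s\in C,\ q\in B .\]
\end{restatable}

\subsection*{Defining the tubes}~

Let $\cO$ be the valuation ring, and let $\varpi\in F$ have $v(\varpi)=1$. Suppose that, for some integer $h\ge1$,
\begin{equation}\label{e:sep}
v(z_p)\ge h\ \text{ for } p\in A,\qquad v(z_q)\le-h\ \text{ for } q\in B .
\end{equation}
Identify the line $w=\beta+\sigma z$ with the pair $(\beta,\sigma)\in F^2$. A \emph{tube of level} $j\in\Z$ is a coset of $(\varpi^{hj}\cO)^2$. Its \emph{children} are the tubes of level $j+1$ contained in it. For a tube $T$, let $n(T)=|L\cap T|$. For $S\subset Q$, let $S(T)$ be the set of points of $S$ lying on some line of $T$; this line need not belong to $L$.

Fix $(\beta_0,\sigma_0)$ in a tube $T$ of level $j$. The lines of $T$ are $(\beta_0+\varpi^{hj}a,\ \sigma_0+\varpi^{hj}b)$ with $a,b\in\cO$. The children $T_{ab}$ are indexed by the residues of $a$ and $b$ modulo $\varpi^h$. A point $p$ lies on the line with parameters $a,b$ if and only if
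\begin{equation}\label{e:digit}
y_p:=\varpi^{-hj}(w_p-\beta_0-\sigma_0z_p)=a+bz_p .
\end{equation}
By \eqref{e:sep}, a point $p\in A$ belongs to $A(T)$ exactly when $y_p\in\cO$. It then belongs to $A(T_{ab})$ exactly when $y_p\equiv a\pmod{\varpi^h}$. Similarly, $q\in B$ belongs to $B(T)$ exactly when $y_q/z_q\in\cO$, and then to $B(T_{ab})$ exactly when $y_q/z_q\equiv b\pmod{\varpi^h}$. Thus there are partitions
\begin{equation}\label{e:rect}
A(T)=\bigsqcup_aA_a,\quad B(T)=\bigsqcup_bB_b,\qquad\text{with}\quad A(T_{ab})=A_a,\quad B(T_{ab})=B_b .
\end{equation}

Fix a tube $T_0$ containing $L$. Each $\ell\in L$ lies in a unique sequence of tubes
\[ T_0=T_0(\ell)\supset T_1(\ell)\supset T_2(\ell)\supset\cdots,\]
each a child of the previous one. For large $k$ we have $A(T_k(\ell))=A\cap\ell$, which has two points. Since two points determine a line, every tube satisfies
\begin{equation}\label{e:triv}
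n(T)\le|A(T)|^2,\qquad n(T)\le|B(T)|^2 .
\end{equation}

\subsection*{Branching of tubes}~

We need two facts. The first is that along a typical line no single step is very large. It relies on there being two points of $A$ and two of $B$ on each line.

\begin{restatable}{lemma}{normalLines}\label{l:normal}
Assume \eqref{e:sep}, and that each line of $L$ contains exactly two points of $A$ and two of $B$. Suppose that $|L|\ge m^2/D$, where $D\ge16\log m$. Call $\ell\in L$ \emph{normal} if its tubes $T_k=T_k(\ell)$ satisfy, for all $k\ge0$,
\begin{enumerate}[(i)]
\item $|A(T_k)|^2\le D^2n(T_k)$,
\item $|A(T_{k+1})|\ge D^{-4}|A(T_k)|$.
\end{enumerate}
Then at least half of the lines of $L$ are normal.
\end{restatable}

The second fact will show that the tubes cannot branch often. It will be applied to the additive group of the residue field, and it is the reason for requiring characteristic zero.

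\begin{restatable}{lemma}{youngLoss}\label{l:young}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let $g_1,g_2,g_3$ be finitely supported probability distributions on a torsion-free abelian group, and put $\tau_{ab}=\big(g_1(a)g_2(b)g_3(a+b)\big)^{2/3}$. Then
\[ \sum_{a,b}\tau_{ab}\big(1+c_0(1-\tau_{ab})\big)\le1 .\]
\end{restatable}

\subsection*{Proof of Proposition \ref{p:upper}}~

Put $M=\exp(c_1\sqrt{\log m})$, with $c_1$ to be chosen. Suppose that $m$ is large in terms of $c_1$ and that there are at least $m^2/M$ deep lines. We will show that
\begin{equation}\label{e:goal}
\log m\ll(\log M)^2,
\end{equation}
with an implied constant independent of $c_1$. For small $c_1$ this is a contradiction, which proves the proposition. As $m$ is large, $M\ge16\log m$, and each fixed power of $M$ appearing below is at most $\sqrt m$.

Apply Lemma \ref{l:sets} and put $D=M^7$, so that $|L|\ge m^2/D$.

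\paragraph{\textbf{Fixing the leading term on $C$}}
The \emph{leading term} of $z\in F^*$ is its class modulo the multiplicative group $1+\varpi\cO$. We first find many lines whose points in $C$ have $z$-coordinates with the same leading term.

Adjoin a square root of $\varpi$ to $F$, and renormalise $v$ and $\varpi$. This doubles all the old valuations and preserves the residue field. We can now dilate the $z$-coordinate so that the largest and smallest values of $v(z_s)$ on $C$ are $h-1$ and $-(h-1)$, for some integer $h\ge1$. Then \eqref{e:sep} holds and Lemma \ref{l:normal} applies.

By \eqref{e:triv}, $|A(T_0)|\ge m/\sqrt D$. For a normal line $\ell$, let $T^*(\ell)$ be its first tube with $|A(T)|\le m/D^2$, and let $T^{**}(\ell)$ be the next one. Properties (ii) and (i) give
\[ |A(T^{**}(\ell))|\ge m/D^{10},\qquad n(T^{**}(\ell))\ge m^2/D^{22}.\]
Any two of the tubes $T^*(\ell)$ are equal or disjoint, so the same is true of the tubes $T^{**}(\ell)$. Since $|L|\le m^2$, there are at most $D^{22}$ distinct tubes $T^{**}(\ell)$.

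Call $s\in C$ \emph{rich} if it lies on more than $m/D^2$ normal lines. Distinct lines through $s$ share no point of $A$, so at most $m/D^2$ lines of $L$ through $s$ belong to any one tube $T^*$. A rich point $s$ therefore lies on normal lines $\ell=(\beta,\sigma)$ and $\ell'=(\beta',\sigma')$ with $T^*(\ell)\cap T^*(\ell')=\emptyset$. If $j$ is the smaller of the levels of these two tubes, then
\[ \min\{v(\beta-\beta'),\,v(\sigma-\sigma')\}<hj .\]
We have $z_s=-(\beta-\beta')/(\sigma-\sigma')$ and $|v(z_s)|<h$, so both valuations are less than $h(j+1)$. The tubes $T^{**}(\ell)$ and $T^{**}(\ell')$ have level at least $j+1$, so they determine $\beta-\beta'$ and $\sigma-\sigma'$ modulo $\varpi^{h(j+1)}\cO$. They therefore determine the leading term of $z_s$. Thus the rich points have at most $D^{44}$ different leading terms.

At most $m^2/D^2\le|L|/4$ normal lines pass through points of $C$ that are not rich. Hence some leading term, represented by $\zeta\in F^*$, accounts for at least $|L|/(4D^{44})$ lines. Keep only the points of $C$ with this leading term, and the lines of $L$ through them. Divide the $z$-coordinate by $\zeta$. Now \eqref{e:sep} holds with $h=1$, and
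\begin{equation}\label{e:one}
z_s\equiv1\pmod\varpi\quad\text{for all }s\in C,\qquad |L|\ge m^2/E,\quad\text{where } E=D^{46}.
\end{equation}

\paragraph{\textbf{Adding up the losses}}
Form the tubes afresh, with $h=1$. Their children are now indexed by pairs $(a,b)$ of elements of the residue field. By \eqref{e:digit} and \eqref{e:one}, a point $s\in C$ belongs to $C(T)$ exactly when $y_s\in\cO$, and then to $C(T_{ab})$ exactly when $y_s\equiv a+b\pmod\varpi$. So, alongside \eqref{e:rect}, we have a partition
\[ C(T)=\bigsqcup_eC_e,\qquad\text{with}\quad C(T_{ab})=C_{a+b}.\]
Put
\[ \Phi(T)=\big(|A(T)|\,|B(T)|\,|C(T)|\big)^{2/3}.\]
If $T$ meets $L$, then $1\le\Phi(T)\le m^2$. Apply Lemma \ref{l:young} to the distributions $|A_a|/|A(T)|$, $|B_b|/|B(T)|$ and $|C_e|/|C(T)|$. This gives
\begin{equation}\label{e:step}
\sum_{T'\text{ child of }T}\Phi(T')\left(1+c_0\Big(1-\frac{\Phi(T')}{\Phi(T)}\Big)\right)\le\Phi(T).
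\end{equation}

Choose $k_*$ so large that the tubes $T_{k_*}(\ell)$, $\ell\in L$, are distinct and satisfy $|A(T_{k_*}(\ell))|=2$. Write $\tau_k(\ell)=\Phi(T_{k+1}(\ell))/\Phi(T_k(\ell))\in(0,1]$. Iterating \eqref{e:step}, we obtain
\[ \sum_{\ell\in L}\ \prod_{0\le k<k_*}\big(1+c_0(1-\tau_k(\ell))\big)\le\Phi(T_0)\le m^2 .\]
By Lemma \ref{l:normal}, with $E$ in place of $D$, there are at least $m^2/(2E)$ normal lines. For one of them the product is at most $2E$. Fix this line and omit it from the notation. Taking logarithms gives
\begin{equation}\label{e:few}
\sum_{k<k_*}(1-\tau_k)\ll\log E .
\end{equation}

Let $\theta_k=|A(T_{k+1})|/|A(T_k)|$. Then $\tau_k\le\theta_k^{2/3}\le1-\frac23(1-\theta_k)$. By normality $\theta_k\in[E^{-4},1]$, and on this interval convexity gives $\log(1/\theta)\le8(1-\theta)\log E$. Hence, by \eqref{e:few},
\[ \log\frac{|A(T_0)|}{2}=\sum_{k<k_*}\log\frac1{\theta_k}\le12\log E\sum_{k<k_*}(1-\tau_k)\ll(\log E)^2 .\]
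Finally, $|A(T_0)|\ge m/\sqrt E$ by \eqref{e:triv}, and $E=M^{322}$. This proves \eqref{e:goal}, and with it Proposition \ref{p:upper}. \qed

\subsection*{Conclusion of the proof of Theorem \ref{t:main}}~

By Proposition \ref{p:lower}, it suffices to show that the incidences $(x,\ell)$ with $\ell$ deep in $Q(x)$ form a negligible set. There are at most $N/m$ classes, each of size between $m$ and $2m$.

By Theorem \ref{t:ST}, the number of incidences with $|\ell\cap Q(x)|\ge Kt$ is $O(Nm/(K^2t^2)+N)$. This is negligible by \eqref{e:negl}. By Proposition \ref{p:upper}, the number of the other incidences with deep lines is
\[ \ll Kt\cdot\frac Nm\cdot m^2\exp\big(-c_1\sqrt{\log m}\big)\ll\frac{Kt^3N^2}{r^2}\exp\Big(-c_1\sqrt{\log(N/r^2)}\Big)\le\frac{N^2}{K^2r^2}.\]
Here we used $m\ge N/r^2$ and then \eqref{e:par}. \qed

\section{Proof of Theorem \ref{t:angles}}

Two rays give $f_\alpha(N)\gg N^2$ for every $\alpha$, and \eqref{e:PS} is the upper bound in part (2). It remains to prove the upper bound in part (1) and the lower bound in part (2).

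\subsection{Invoking Theorem \ref{t:main}}~

Let $\cot\alpha$ be transcendental. Then so is
\[ \lambda=e^{2i\alpha}=\frac{\cot\alpha+i}{\cot\alpha-i}.\]
Let $P$ have $N\ge4$ points, and let $F$ be the field generated by $\lambda$ and all the $z_p,w_p$. Complete $\lambda$ to a transcendence basis of $F$ over $\Q$, and let $F_0$ be the field generated by the other basis elements. The order of vanishing at $\lambda=0$ is a discrete valuation of $F_0(\lambda)$ that is trivial on $F_0$. Extend it to the finite extension $F$, and normalise. We obtain an admissible valuation with $v(\lambda)>0$.

Write $|\ell|$ for $|\ell\cap P|$. A \emph{corner} is a triple $(x,\ell,\ell')$ with
\[ x\in P\cap\ell\cap\ell',\qquad \sigma_{\ell'}=\lambda^{\pm1}\sigma_\ell,\qquad |\ell|\ge|\ell'|\ge2 .\]
If $\angle pxq=\alpha$, then the lines $xp$ and $xq$, in some order, form a corner at $x$. The number of occurrences of $\alpha$ is therefore at most
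\begin{equation}\label{e:corners}
2\sum_{\text{corners}}|\ell|\,|\ell'| .
\end{equation}
Each incidence takes part in $O(1)$ corners, and every corner has $v(\sigma_\ell)\ne v(\sigma_{\ell'})$.

Consider first the corners with $|\ell|\ge\sqrt N$. For a fixed $\ell$, the lines $\ell'$ are distinct and have only two possible directions, so the sum of $|\ell'|$ is at most $2N$. By Theorem \ref{t:ST}, the sum of $|\ell|$ over these lines $\ell$ is $O(N)$. So these corners contribute $O(N^2)$ to \eqref{e:corners}.

Every other corner has $r\le|\ell|<2r$ for a power of two $r$ with $2\le r\le\sqrt N$. Fix $r$ and let $K=K(N,r)$. By Theorem \ref{t:ST} there are $O(N^2/r^2)$ such corners, so those with $|\ell'|<r/K$ contribute $O(N^2/K)$. In each remaining corner both lines belong to $\cL$. Their slopes have different valuations, so one of the two incidences is deleted in Theorem \ref{t:main}. Hence there are $O(K^{-2}N^2/r^2)$ remaining corners, and they contribute $O(N^2/K^2)$.

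Summing over $r$ and using \eqref{e:K}, we conclude that
\[ f_\alpha(N)\ll N^2\left(1+\sum_{k\ge1}2^{-ck}+\sum_{k\ge0}\exp\big(-c\sqrt{k\log4}\big)\right)\ll N^2 .\]

\subsection{Conclusion of the proof of Theorem \ref{t:angles}}\label{s:alg}~

Let $\cot\alpha$ be algebraic, of degree $d$. We replace the planar lattices of \cite{PS} by grids over a number field, of the kind used for incidences in \cite{GS,Cur}. In this subsection all constants may depend on $\alpha$, and we identify $\R^2$ with $\C$.

Choose a positive integer $b$ such that $\xi=b\cot\alpha$ is an algebraic integer. Then $\mu=\xi+ib$ has argument $\alpha$. For $S\ge1$ let
\[ I_S=\Big\{\sum_{j=0}^{d-1}a_j\xi^j:\ a_j\in\Z,\ |a_j|\le S\Big\}\subset\R,\qquad G_S=I_S+iI_S .\]
We have $|G_S|=\Theta(S^{2d})$. Since $\xi$ is an algebraic integer, there is a constant $C_0\ge1$ such that $su$ and $s\mu u$ lie in $G_{C_0SS'}$ whenever $s\in I_S$ and $u\in G_{S'}$.

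Below, $S\ge2$ runs over the powers of two. Let $\mathcal R_S$ be the set of ratios of two positive elements of $I_S$. By Ungar's theorem \cite{Ung}, $n$ non-collinear points determine at least $n-1$ directions. Apply this to $G_{S/2}$. Apart from the horizontal and the vertical, each of its directions has gradient in $\pm\mathcal R_S$. Thus
\begin{equation}\label{e:ratios}
|\mathcal R_S|\ge\tfrac12\big(|G_{S/2}|-3\big)\gg S^{2d}.
\end{equation}

Let $H$ be a large power of two and take $P=G_{2C_0H}$. For $\kappa\in\mathcal R_H$, let $S(\kappa)$ be the least $S$ with $\kappa\in\mathcal R_S$. Fix a representation $\kappa=s'/s$ with positive $s,s'\in I_{S(\kappa)}$. For every $x\in G_{C_0H}$ and every non-zero $u\in G_{H/S(\kappa)}$, the triple
\[ (x+su,\ x,\ x+s'\mu u)\]
lies in $P$ and has the angle $\alpha$ at $x$. The triple determines $x$ and $\kappa$, hence $s$, and hence $u$. So these triples are distinct. By \eqref{e:ratios}, their number is
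\[ \gg H^{4d}\sum_{\kappa\in\mathcal R_H}S(\kappa)^{-2d}\gg H^{4d}\sum_{S\le H}|\mathcal R_S|\,S^{-2d}\gg H^{4d}\log H .\]
The middle step holds because $\sum_{S\ge S(\kappa)}S^{-2d}\ll S(\kappa)^{-2d}$.

Given a large $N$, take the largest $H$ with $|P|\le N$, and add arbitrary points to reach $N$. Then $H^{2d}\gg N$, and so $f_\alpha(N)\gg N^2\log N$. \qed

\section{Proof of Lemmata}\label{s:lemmata}

We restate each lemma before proving it.

\threeSets*

\begin{proof}
Since $z$-balls are nested or disjoint, we can order $Q$ so that every $z$-ball is an interval. Cut this order into at most $3M$ \emph{blocks}, each consisting of at most $m/M$ consecutive points. At most $m^2/(2M)$ unordered pairs lie within a block. Hence at least $m^2/(2M)$ deep lines contain at most one point of each block.

Take such a line. It contains points $p_1,\dots,p_{13}$ for which the numbers $\delta_k=\|z_{p_k}-z_{p_1}\|$ are strictly increasing. Let $U\subset U'$ be the $z$-balls about $p_1$ of radii $\delta_4$ and $\delta_9$. Four of the thirteen points lie in $U$, five in $U'\setminus U$, and four outside $U'$. They lie in thirteen different blocks.

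Each of $U$ and $U'$ is an interval, so it meets at most two blocks without containing them. Among the thirteen blocks we can therefore choose two contained in $U$, one contained in $U'\setminus U$, and two disjoint from $U'$.

The same ordered choice of five blocks is made for a set $L$ of at least $m^2/(2M(3M)^5)$ lines. Let $A$ be the union of the first two blocks, $C$ the third, and $B$ the union of the last two. Fix any one line of $L$, and translate so that $z_{p_1}=0$ for this line. Then $\|z\|\le\delta_4$ on $A$, $\delta_4<\|z\|\le\delta_9$ on $C$, and $\|z\|>\delta_9$ on $B$.
\end{proof}

\normalLines*

\begin{proof}
We consider only tubes contained in $T_0$. Call $T$ \emph{sparse} if $n(T)<|A(T)||B(T)|/D$. By \eqref{e:rect}, disjoint tubes have disjoint rectangles $A(T)\times B(T)$. The maximal sparse tubes are disjoint, so together they contain at most
\[ \frac{|A||B|}{D}\le\frac{m^2}{4D}\le\frac{|L|}4\]
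lines of $L$. If $T$ meets $L$ and is not sparse, then \eqref{e:triv} gives
\[ |A(T)|\le\frac{Dn(T)}{|B(T)|}\le D\sqrt{n(T)}.\]
So the set $L'$ of lines satisfying (i) for all $k$ has $|L'|\ge3|L|/4$.

Say that $\ell$ \emph{jumps} at $T_k(\ell)$ if (ii) fails for this $k$. For an integer $e\ge0$, consider the tubes with $2^e\le n(T)<2^{e+1}$. None of them contains two disjoint others. They therefore form descending chains, whose top tubes are pairwise disjoint. Fix one such chain, with top tube $T^+$, and suppose that some line of $L'$ jumps at one of its tubes. That line belongs to $T^+$, so
\begin{equation}\label{e:top}
|A(T^+)|^2\le D^2n(T^+).
\end{equation}

Fix $p\in A(T^+)$. For each tube $T$ of the chain with $p\in A(T)$, let $X(T)$ be the part containing $p$ in the partition \eqref{e:rect} of $A(T)$. These sets decrease along the chain. Indeed, if $T'$ is a child of $T$ and $p\in A(T')$, then $X(T')\subset A(T')=X(T)$.

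If a line through $p$ jumps at $T$, then its second point of $A$ lies in $X(T)$, and $|X(T)|<D^{-4}|A(T^+)|$. All these second points lie in the first set $X(T)$ that is this small. So at most $D^{-4}|A(T^+)|$ lines through $p$ jump along the chain. Summing over $p$ and using \eqref{e:top}, at most $D^{-2}n(T^+)$ lines jump along the chain.

For each $e$, the sum of $n(T^+)$ over the chains is at most $|L|$. Since $|L|\le m^2$, at most $4\log m$ values of $e$ occur. Hence at most $4D^{-2}|L|\log m\le|L|/4$ lines of $L'$ ever jump. The other lines of $L'$ are normal.
\end{proof}

\youngLoss*

\begin{proof}
Put $\phi_k=\sqrt{g_k}$, and write $\phi^s(a)=\phi(a+s)$ for translates. The functions
\[ \psi_1(a,b)=\phi_1(a)\phi_2(b),\qquad \psi_2(a,b)=\phi_1(a)\phi_3(a+b),\qquad \psi_3(a,b)=\phi_2(b)\phi_3(a+b)\]
are unit vectors in $\ell^2$. By the inequality of arithmetic and geometric means,
\[ \tau=(\psi_1\psi_2\psi_3)^{2/3}\le\tfrac13(\psi_1\psi_2+\psi_1\psi_3+\psi_2\psi_3).\]
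Set $\eta=1-\sum_{a,b}\tau_{ab}$. Summing the last inequality gives
\begin{equation}\label{e:hell}
\|\psi_1-\psi_2\|_2^2+\|\psi_1-\psi_3\|_2^2+\|\psi_2-\psi_3\|_2^2\le6\eta .
\end{equation}
In particular $\eta\ge0$. It suffices to show that $\sum\tau_{ab}(1-\tau_{ab})\ll\eta$. This sum is at most $1$, so we may assume that $\eta\le10^{-5}$.

The first two terms of \eqref{e:hell} give
\begin{equation}\label{e:avg}
\sum_ag_1(a)\|\phi_2-\phi_3^a\|_2^2\le6\eta,\qquad\sum_bg_2(b)\|\phi_1-\phi_3^b\|_2^2\le6\eta .
\end{equation}
Let $\Sigma=\{a:\|\phi_2-\phi_3^a\|_2\le0.1\}$. This set is finite, since the supports of $\phi_2$ and $\phi_3^a$ must meet. By \eqref{e:avg}, we have $g_1(\Sigma)\ge1-600\eta\ge0.99$, and $\phi_1$ is within $0.1$ of some translate of $\phi_3$.

Let $s\in\Sigma-\Sigma$. The triangle inequality gives, in turn,
\[ \|\phi_3-\phi_3^s\|_2\le0.2,\qquad\|\phi_3-\phi_3^{2s}\|_2\le0.4,\qquad\|\phi_1-\phi_1^{2s}\|_2\le0.6 .\]
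If $\Sigma+2s$ were disjoint from $\Sigma$, then the restrictions of $\phi_1$ and $\phi_1^{2s}$ to $\Sigma$ would have norms at least $0.9$ and at most $0.1$ respectively. This contradicts the last bound. So the finite set $\Sigma-\Sigma$ is closed under doubling. As the group is torsion-free, $\Sigma-\Sigma=\{0\}$.

Thus $g_1(a_0)\ge1-600\eta$ for some $a_0$. By symmetry, $g_2(b_0)\ge1-600\eta$ for some $b_0$. Away from $(a_0,b_0)$ the function $\psi_1$ therefore has norm $O(\sqrt\eta)$, and by \eqref{e:hell} so do $\psi_2$ and $\psi_3$. All three are non-negative unit vectors, so they take values $1-O(\eta)$ at $(a_0,b_0)$. Hence $\tau_{a_0b_0}=1-O(\eta)$, and
\[ \sum_{a,b}\tau_{ab}(1-\tau_{ab})\le1-\tau_{a_0b_0}^2\ll\eta .\qedhere\]
\end{proof}

\end{document}
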